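\documentclass[reqno,12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newenvironment{pf}{\noindent\emph{Proof.}}{\hfill$\Box$\medskip}

\begin{document}
\title{\bf Linear Independence of Ap\'ery-Like Sums\\ and Other Values of $G$-Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that at least $c(s/\log s)^{2/3}$ of the Ap\'ery-like sums
$\sum_m (-1)^m m^{-i}\binom{2m}{m}^{-1}$, $2\le i\le s$, are linearly
independent over $\mathbf{Q}$, and likewise without the sign. This
follows from a theorem on an arbitrary non-polynomial $G$-function at a
non-singular algebraic point, which replaces the lower bound of order
$\log s$ due to Fischler and Rivoal by a power of $s$. For polylogarithms
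it improves the bound of order $\sqrt{s/\log s}$ due to Fischler and
Mistiaen.
\end{abstract}

\section{Introduction}

Integer relation searches, such as those of Bailey, Borwein and Bradley
\cite{bbb}, have produced many identities among sums with a central
binomial coefficient in the denominator. When a search finds nothing, one
suspects that the sums are linearly independent, but no computation can
confirm this. Here we prove that many of them are independent. The
argument uses little that is special to binomial coefficients, and we
give it for $G$-functions in general.

Our tool is an interpolation determinant in the sense of Laurent
\cite{laurent}. Its entries are Taylor coefficients of analytic functions
at points well inside a disc, and this makes it very small. If the entries
span a space of low dimension, then a suitable enlargement of the
determinant is an algebraic number of low height. The two facts conflict
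once that number is shown to be non-zero.

The subject starts from the sums
\begin{eqnarray}\label{Sdef}
 S_i(z) &:=& \sum_{m=1}^\infty \frac{z^m}{m^i\binom{2m}{m}}
\end{eqnarray}
and the three classical evaluations
\begin{eqnarray*}
 \zeta(2)=3S_2(1),\qquad \zeta(3)=-\frac52\,S_3(-1),\qquad
 \zeta(4)=\frac{36}{17}\,S_4(1).
\end{eqnarray*}
The second is associated with Ap\'ery's proof that $\zeta(3)$ is
irrational \cite{apery}. The pattern appears to end there. Computations
reported in \cite{bbb} exclude any rational value of moderate height for
$\mathcal{Q}_5=-\zeta(5)/S_5(-1)$, and in higher weight the sums involve
constants built from sixth roots of unity and the golden ratio
\cite{bbk}. Results on zeta values thus do not carry over to
(\ref{Sdef}).

Much is now known about odd zeta values. Ball and Rivoal \cite{br} showed
that those of weight at most $s$ span a space of dimension $\gg\log s$, and
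Fischler \cite{fischler} raised this to $\gg\sqrt{s/\log s}$. The number
of irrational ones is bounded below in \cite{fsz,ly,flsz}, and Fauzan
\cite{fauzan} has posted a proof that $\zeta(5)$ is irrational.

For the sums (\ref{Sdef}), the best result we know comes from a general
theorem of Fischler and Rivoal. Let $K\subset\mathbf{C}$ be a number
field and let $F(x)=\sum A_mx^m\in K[[x]]$ be a \emph{$G$-function}. This
means that $F$ satisfies a linear differential equation over $K(x)$, and
that the conjugates and the common denominator of $A_0,\dots,A_m$ grow at
most geometrically. Let $\alpha\in K$ be non-zero, and suppose that $F$
continues holomorphically along the segment $[0,\alpha]$. For $k,i\ge1$ put
\begin{eqnarray*}
 F_{k,i}(\alpha) &:=& \int_0^1 F(\alpha x)\,x^{k-1}
 \frac{(-\log x)^{i-1}}{(i-1)!}\,dx
 \;=\;\sum_{m=0}^\infty\frac{A_m\alpha^m}{(m+k)^i},
\end{eqnarray*}
the series being valid inside the disc of convergence. Let $\Phi_s$ be the
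$K$-span of the numbers $F_{k,i}(\alpha)$ with $k\ge1$ and $1\le i\le s$.
It is proved in \cite{fr1,fr2} that, unless $F$ is a polynomial,
\begin{eqnarray}\label{FR}
 \log s\;\ll\;\dim_K\Phi_s\;\ll\; s .
\end{eqnarray}
The lower bound has been improved to $\sqrt{s/\log s}$ for polylogarithms
by Fischler \cite{fischler}, and for periodic sequences $A_m$ by Mistiaen
\cite{mistiaen}. In these cases $F$ is a rational function. We obtain a
larger exponent, with no restriction on the $G$-function:

\begin{thm}\label{main}
Let $F\in K[[x]]$ be a $G$-function that is not a polynomial. Let
$\alpha\in K$ be non-zero. Assume that $F$ continues holomorphically along
$[0,\alpha]$, and that $\alpha$ is not a singular point of the minimal
homogeneous differential equation of $F$. Then there is a constant
$c=c(F,\alpha,K)>0$ such that, for all large $s$,
\begin{eqnarray}\label{bound}
 \dim_K\Phi_s &\ge& c\left(\frac{s}{\log s}\right)^{2/3}.
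\end{eqnarray}
\end{thm}

For a given $F$, the condition on singular points removes only finitely
many $\alpha$. For the sums (\ref{Sdef}) with $0<|z|<4$ it removes none.

Section 2 explains where the exponent $2/3$ comes from and which ideas are
borrowed. Section 3 contains the proof. In Section 4 we deduce the bound
(\ref{bound}) for the span of $S_2(z),\dots,S_s(z)$, and treat
polylogarithms and hypergeometric series. We end with the questions that
remain out of reach, among them the irrationality of $\mathcal{Q}_5$.

\section{Discovering Theorem~\ref{main}}

This section is heuristic, and the proof does not depend on it. Take
$\alpha=1$ and consider the Mellin transform
\begin{eqnarray}\label{psi}
 \psi(t) &:=& \int_0^1F(x)\,x^{t-1}\,dx .
\end{eqnarray}
At a positive integer $k$ we have
$\psi(k+\eps)=\sum_{i\ge1}F_{k,i}(1)(-\eps)^{i-1}$, so the first $s$
Taylor coefficients lie in $\Phi_s$. Write $D$ for the dimension of this
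space, fix $s$, and let $n\to\infty$.

Given a function, record its first $a=\lfloor s/2\rfloor$ Taylor
coefficients at each of $n+1,\dots,2n$. This gives $X=an$ numbers. If they
lie in $\Phi_s$, they have $DX$ coordinates in $K$. Suppose that we have
$DX$ such functions, and that their coordinates have height at most $Z$
and form a non-singular matrix. The determinant is then at least
$Z^{-O(DX)}$. Row operations turn $X$ of its rows into actual Taylor
coefficients, and so it is at most $Z^{O(DX)}e^{-cX^2}$. We conclude that
\begin{eqnarray}\label{heur}
 D\log Z &\gg& sn .
\end{eqnarray}
We therefore need many functions of low height. Three observations supply
them.

\begin{enumerate}
\item The function $\psi$ itself is too expensive, since its coefficients
have denominators as large as $e^{sn}$. Multiplying by a suitable product
of binomial coefficients cancels the offending factors and leaves
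$\log Z\ll n\log s$. For polylogarithms this saving is due to Fischler
\cite{fischler}, who obtains it by differentiating in the variable $x$.

\item Taking up to $a$ derivatives in $t$ costs nothing as $n\to\infty$.
This too is exploited in \cite{fischler}. Multiplying by polynomials of
degree less than $T$ adds $O(T\log s)$ to $\log Z$.

\item The dilates $\psi(bt)$ also have coefficients in $\Phi_s$, at a cost
of $O(bn\log s)$. Sums over $b^{-1}\mathbf{Z}$ were used in
\cite{zud18,fsz,ly} to eliminate chosen zeta values. Here they serve to
increase the supply of functions.
\end{enumerate}

With $B$ dilates we have about $aBT$ functions. We need $Dan$ of them, so
$T\approx Dn/B$. Table 1 shows what (\ref{heur}) then gives.

\begin{table}[ht]\begin{center}
\begin{tabular}{|l|l|l|l|}
\hline
Dilates $B$ & Degree $T$ & $\log Z$ & Lower bound for $D$\\
\hline
$1$ & $Dn$ & $Dn\log s$ & $(s/\log s)^{1/2}$\\
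$D^{1/2}$ & $D^{1/2}n$ & $D^{1/2}n\log s$ & $(s/\log s)^{2/3}$\\
\hline
\end{tabular}
\caption{Orders of magnitude, without and with dilation}
\end{center}\end{table}

The gap in this account is non-singularity. We know nothing about the
hypothetical relations in $\Phi_s$, and we cannot expect the matrix to have
full rank. It is enough, however, to show that its column space contains
every vector whose entries are $K$-multiples of one fixed number $v\ne0$.
That is Lemma~\ref{interp} below, a counterpart of Shidlovskii's lemma
\cite{shid} for difference equations. Determinants whose order grows with
$n$ also appear in \cite{zud17,fauzan,flsz}, and \cite{flsz} uses a
first-order difference equation to prove non-vanishing.

\section{Proof of Theorem~\ref{main}}

Replacing $F(x)$ by $F(\alpha x)$, we assume $\alpha=1$. The constants
$C_1,C_2,\dots$ depend only on $F$ and $K$.

We say that a finite subset of $K$ has \emph{size at most $Z$} if its
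elements have a common denominator at most $Z$ and all their conjugates
have modulus at most $Z$. A \emph{$G$-sequence} is a sequence in $K$ whose
first $N$ terms have size at most $C^N$, for some $C$ and all $N$. Such
sequences are closed under sums, termwise products, shifts and partial
summation.

\subsection*{The difference equations}

Put $\theta=x\,d/dx$. Let $L$ be the minimal operator of $F$, with coprime
polynomial coefficients, and let $\mu$ be its order. We use the following
consequences of the theorems of Andr\'e, Chudnovsky and Katz; see
\cite[\S3]{andre} and \cite[\S4.1, Lemmas 1 and 2]{fr1}. Up to a constant
and a power of $x$,
\begin{eqnarray*}
 L &=& \sum_{j=0}^{\ell}x^jP_j(-\theta-j),\qquad P_j\in K[t],\quad
 \deg P_j\le\mu .
\end{eqnarray*}
The polynomials $P_0$ and $P_\ell$ have degree $\mu$ and rational roots.
Choose an integer $k_0\ge1$ exceeding all these roots. Then every
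$K$-valued solution of
\begin{eqnarray}\label{homog}
 \sum_{j=0}^{\ell}P_j(k)\,u_{k+j} &=& 0,\qquad k\ge k_0,
\end{eqnarray}
is a $G$-sequence. So is the reciprocal of the Casorati determinant of a
basis of such solutions.

We scale $L$ so that $P:=P_\ell$ is monic. Let
$\chi(x)=\lim_{t\to\infty}t^{-\mu}\sum_jP_j(t)x^j$. Up to sign this is the
coefficient of $\theta^\mu$ in $L$. Since $1$ is not a singular point,
$\chi(1)\ne0$. For the same reason the $K$-span $V$ of the numbers $1$ and
$(\theta^iF)(1)$, $i\ge0$, has finite dimension. Let $v_1,\dots,v_\nu$ be
a basis of $V$, and let $\cC$ be the $K(t)$-span of $V$ in
$\mathbf{C}(t)$.

Subtracting Taylor polynomials from $F$ in (\ref{psi}) shows that $\psi$
is meromorphic on $\mathbf{C}$. It has at most simple poles, at the points
$t=-m$ with $m\ge0$, and the residue at $-m$ is $A_m$. Integration by parts
in $\int_0^1(LF)x^{t-1}dx=0$ gives
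\begin{eqnarray}\label{rec}
 \sum_{j=0}^{\ell}P_j(t)\,\psi(t+j) &=& w(t),\qquad w\in V[t],\quad
 \deg w<\mu .
\end{eqnarray}

We also need the shortest recurrence. Let $r$ be minimal such that
$\sum_{j=0}^rR_j(-m)A_{m-j}=0$ for all large $m$, with $R_j\in K[t]$ not
all zero. Then $r\le\ell$ because $LF=0$, and $r\ge1$ because $F$ is not a
polynomial. Minimality gives $R_0R_r\ne0$. The operator
$\sum_jx^jR_j(-\theta-j)$ sends $F$ into $K[x]$, so the same integration by
parts yields
\begin{eqnarray}\label{minrec}
 \sum_{j=0}^{r}R_j(t)\,\psi(t+j) &\in& \cC .
\end{eqnarray}

Fix a positive integer $q$ divisible by $r!$ and by the order of each root
of unity that is a zero of $\chi$.

Now fix $s\ge3$. Put $H=\Phi_s+V$, which has finite dimension by
(\ref{FR}), and set
\begin{eqnarray*}
 D=\dim_KH,\quad a=\lfloor s/2\rfloor,\quad B=\lceil\sqrt D\,\rceil,\quad
 \cB=\{1,\,1+q,\,\dots,\,1+(B-1)q\}.
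\end{eqnarray*}
Let $\cM$ be the $K(t)$-span of the meromorphic functions
\begin{eqnarray}\label{gens}
 v_1,\dots,v_\nu\quad\mbox{and}\quad\psi^{(p)}(bt+j)\qquad
 (b\in\cB,\ 0\le p<a,\ 0\le j<r).
\end{eqnarray}
By (\ref{minrec}) and its derivatives, $\cM$ contains these
$\psi^{(p)}(bt+j)$ for every $j\ge0$. Hence $\cM$ is preserved by the shift
$(\sigma g)(t)=g(t+1)$. We call a $K(t)$-subspace $\cL\subset\cM$
\emph{stable} if $\sigma\cL\subset\cL$.

\begin{lem}\label{indep}
The functions (\ref{gens}) are linearly independent over $K(t)$. Thus
$\cM$ has dimension $M:=\nu+rBa$.
\end{lem}

\begin{pf}
Consider a relation with coefficients in $K[t]$. If it involves only the
$v_i$, it is trivial. Otherwise take the largest $b$ that occurs, and then
the largest $p$ that occurs with this $b$. Let $c_j(t)$ be the coefficient
of $\psi^{(p)}(bt+j)$, and put
\begin{eqnarray*}
 u_m &=& \sum_{j=0}^{r-1}c_j(-m/b)\,A_{m-j}.
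\end{eqnarray*}
If $m\ge r$ is prime to $b$, the terms with a smaller dilation are regular
at $t=-m/b$. The coefficient of $(bt+m)^{-p-1}$ in the relation therefore
gives $u_m=0$. Since $b$ is prime to $r!$, the sequence $u$ vanishes at
$bl+1,\dots,bl+r$ for every large $l$.

Identify sequences that agree for large $m$. The shifts of $(A_m)$ then
span a space of dimension at most $r$ over $K(m)$. Hence $u$ satisfies a
non-trivial recurrence of order at most $r$ with polynomial coefficients.
It follows that $u_m=0$ for all large $m$, against the minimality of $r$.
\end{pf}

\begin{lem}\label{socle}
There is a non-zero $v\in V$ that belongs to every stable subspace of
$\cM$ of codimension less than $M/\nu$.
\end{lem}

\begin{pf}
We first show that each non-zero $g\in\cM$ satisfies
\begin{eqnarray}\label{asym}
 g(t) &\sim& \gamma\,t^{d}\qquad(t\to+\infty)
\end{eqnarray}
for some $\gamma\ne0$ and $d\in\mathbf{Z}$. We may assume that $g$ has
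polynomial coefficients in the basis (\ref{gens}). The function
$\psi^{(p)}(bt+j)$ is the Laplace transform of
$b^{-1}(-u/b)^pe^{-ju/b}F(e^{-u/b})$. The latter is analytic at each point
of $[0,\infty)$, and its derivatives grow at most polynomially.
Integrating by parts, we write $g$ as a polynomial plus the Laplace
transform of a function $h$ with the same two properties. If the
polynomial is non-zero, (\ref{asym}) is clear. If it is zero, then $h\ne0$,
so $h$ vanishes to finite order at $0$, and Watson's lemma gives
(\ref{asym}).

Next we show that a non-zero stable subspace $\cL$ meets $\cC$
non-trivially. Let $\mathcal{O}\subset K(t)$ be the local ring at
infinity. Let $\Lambda\subset\cM/\cC$ be the $\mathcal{O}$-module generated
by the classes of $\psi^{(p)}(bt+j)$ with $b\in\cB$, $0\le p<a$ and
$0\le j<\ell$. By (\ref{rec}), the vector $y_0(t)=(\psi(t+j))_{0\le j<\ell}$
satisfies
\begin{eqnarray*}
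 y_0(t+1) &\equiv& G_0(t)\,y_0(t)\pmod{\cC},
\end{eqnarray*}
where $G_0$ is a companion matrix with entries in $\mathcal{O}$, and
$G_0(\infty)$ has characteristic polynomial $\chi$. Iterate this relation
$b$ times and differentiate $p$ times. Derivatives of elements of
$\mathcal{O}$ lie in $t^{-1}\mathcal{O}$, so
\begin{eqnarray*}
 y_0^{(p)}(bt+b) &\equiv& G_0(\infty)^b\,y_0^{(p)}(bt)
 \pmod{t^{-1}\Lambda}.
\end{eqnarray*}
Thus $\sigma$ preserves $\Lambda$, and its eigenvalues on the
finite-dimensional $K$-space $\Lambda/t^{-1}\Lambda$ have the form
$\omega^b$ with $\chi(\omega)=0$ and $b\in\cB$. If $\omega^b=1$, the order
of $\omega$ divides both $b$ and $q$, so $\omega=1$. But $\chi(1)\ne0$.
Hence $\sigma-1$ is injective on $\Lambda/t^{-1}\Lambda$.

Suppose that $\cL\cap\cC=0$, and let $\Lambda'$ consist of those $g\in\cL$
whose class lies in $\Lambda$. This is a non-zero finitely generated
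$\mathcal{O}$-module, preserved by $\sigma$. The space
$\Lambda'/t^{-1}\Lambda'$ embeds in $\Lambda/t^{-1}\Lambda$, so $\sigma-1$
is injective on it, and therefore surjective. Let $d$ be the largest
exponent in (\ref{asym}) for $g\in\Lambda'$. Then
$g\mapsto\lim_{t\to+\infty}t^{-d}g(t)$ is a non-zero $K$-linear map from
$\Lambda'/t^{-1}\Lambda'$ to $\mathbf{C}$. It vanishes on the image of
$\sigma-1$, which is a contradiction.

So $\cL$ contains a non-zero element of $\cC$. Clearing denominators and
applying $\sigma-1$ repeatedly, we find that $\cL\cap V\ne0$.

Finally, intersect $V$ with all stable subspaces of codimension less than
$M/\nu$. Since $\dim_KV=\nu$, at most $\nu$ of them already give the same
intersection. These meet in a stable subspace of codimension less than
$M$, which contains a non-zero element of $V$ by the above.
\end{pf}

We fix such a $v$ and extend it to a basis $\xi_1=v,\xi_2,\dots,\xi_D$ of
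$H$. The size of a subset of $H$ will mean the size of the set of its
coordinates in this basis.

\subsection*{Denominators}

The next lemma is essentially \cite[Lemma 2]{fischler}.

\begin{lem}\label{binom}
Let $Y\ge1$. The coefficients of $\eps^i$ in $\binom{k+\eps}{m}$, for
integers $0\le i\le s$ and $0\le k,m\le Y$, form a set of size at most
$\exp(C_1Y\log s)$.
\end{lem}

\begin{pf}
We have $\binom{k+\eps}{m}=\sum_j\binom{k}{m-j}\binom{\eps}{j}$, and for
$j\ge1$,
\begin{eqnarray*}
 \binom{\eps}{j} &=& (-1)^{j-1}\,\frac{\eps}{j}\prod_{l=1}^{j-1}
 \left(1-\frac{\eps}{l}\right).
\end{eqnarray*}
The moduli of the coefficients of $\binom{\eps}{j}$ add up to $1$, so the
numbers in question have modulus at most $2^Y$. They are integer
combinations of reciprocals of products of at most $s$ distinct integers
in $[1,Y]$. A prime power $z$ divides at most
$\min(s,\lfloor Y/z\rfloor)$ factors of such a product. Hence the product
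divides $\prod_{l=1}^s\mathrm{lcm}(1,\dots,\lfloor Y/l\rfloor)$. Since
$\mathrm{lcm}(1,\dots,y)\le3^y$, this is at most $3^{Y(1+\log s)}$.
\end{pf}

Write $P(t)=\prod_{i=1}^\mu(t+\lambda_i)$ with $\lambda_i\in\mathbf{Q}$.
For $N\ge1$ define
\begin{eqnarray*}
 Q_N(t)=\frac{P(t-1)\cdots P(t-N)}{N!^{\,\mu}}
 =\prod_{i=1}^\mu\binom{t+\lambda_i-1}{N},\qquad
 \Psi_j(t)=Q_N(t)\,\psi(t+j).
\end{eqnarray*}
We shall use two standard facts. First,
$|\binom{z}{m}|\le2^{|z|+m+1}$ for complex $z$. Second,
$d^{2m}\binom{z}{m}$ is an integer when $z$ is rational with denominator
$d$.

\begin{lem}\label{arith}
Let $N$ be large in terms of $s$. The coefficients of $\eps^i$ in
$\Psi_j(k+\eps)$, for $0\le i<s$, $0\le j<\ell$ and $k_0\le k\le N$, lie in
$H$ and form a set of size at most $\exp(C_2N\log s)$.
\end{lem}

\begin{pf}
Let $y(t)$ be the column vector $y_0(t)$ followed by $v_1,\dots,v_\nu$. By
(\ref{rec}),
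\begin{eqnarray*}
 y(t+1)=G(t)\,y(t),\qquad G=\begin{pmatrix}G_0&G_1\\0&I\end{pmatrix},
\end{eqnarray*}
where the entries of $PG$ are polynomials over $K$ of degree at most $\mu$.
For $k\ge k_0$ put $U(k)=G(k-1)\cdots G(k_0)$, and define $U_0(k)$ from
$G_0$ in the same way. Then
\begin{eqnarray*}
 U(k)=\begin{pmatrix}U_0(k)&0\\0&I\end{pmatrix}
 \begin{pmatrix}I&U_1(k)\\0&I\end{pmatrix},\qquad
 U_1(k)=\sum_{l=k_0}^{k-1}U_0(l+1)^{-1}G_1(l).
\end{eqnarray*}
The entries of $U_0(k)^{\pm1}$ are $G$-sequences, by the facts quoted at
(\ref{homog}) and Cramer's rule. The entries of $G_1(k)$ are $G$-sequences
because $P$ has rational roots. Hence the entries of $U(k)^{\pm1}$ are
$G$-sequences.

For $k_0\le k\le N$ consider
\begin{eqnarray*}
 E_k(\eps) &=& Q_N(k+\eps)\,G(k-1+\eps)\cdots G(k_0+\eps).
\end{eqnarray*}
We have $Q_N(k+\eps)=N!^{-\mu}\prod_{l=k-N}^{k-1}P(l+\eps)$, and
$k-N<k_0$. So all denominators cancel, and the entries of $E_k$ are
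polynomials of degree at most $\mu N$. At an integer $m$ with
$0\le m\le\mu N$,
\begin{eqnarray*}
 E_k(m) &=& Q_N(k+m)\,U(k+m)\,U(k_0+m)^{-1}.
\end{eqnarray*}
The entries of all these matrices together have size at most $C_3^N$.
Newton's interpolation formula reads
\begin{eqnarray*}
 E_k(\eps) &=& \sum_{m=0}^{\mu N}\binom{\eps}{m}
 \sum_{l=0}^m(-1)^{m-l}\binom ml E_k(l).
\end{eqnarray*}
By Lemma~\ref{binom}, the coefficients of order less than $s$ in all the
$E_k$ have size at most $\exp(C_4N\log s)$. Finally,
$Q_N(k+\eps)\,y(k+\eps)=E_k(\eps)\,y(k_0+\eps)$. The first $s$ Taylor
coefficients of $y$ at $k_0$ lie in $H$ and do not depend on $N$. The lemma
follows.
\end{pf}

\subsection*{Interpolation}

From now on $n$ is large in terms of $s$. Implied constants may depend on
$s$ but not on $n$. Put
\begin{eqnarray*}
 X=an,\qquad N=2qBn,\qquad T=\lceil 2\nu Dan/M\rceil .
\end{eqnarray*}
By Lemma~\ref{indep} and Leibniz's rule, the functions
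\begin{eqnarray}\label{basis}
 v_1,\dots,v_\nu\quad\mbox{and}\quad\Psi_j^{(p)}(bt)\qquad
 (b\in\cB,\ 0\le p<a,\ 0\le j<r)
\end{eqnarray}
form a basis of $\cM$. The letters $f$ and $\tilde f$ will denote members
of this basis. Put $T_f=T+\mu N$ if $f$ is one of the $v_i$, and $T_f=T$
otherwise. Our \emph{test functions} are
\begin{eqnarray*}
 g(t)=\binom tm f(t),\qquad 0\le m<T_f,
\end{eqnarray*}
and to each we attach the vector
\begin{eqnarray*}
 J(g) &=& \left(\frac{g^{(i)}(k)}{i!}\right)_{n<k\le2n,\ 0\le i<a}.
\end{eqnarray*}
This involves Taylor coefficients of $\Psi_j$ of order at most $2a-2<s$,
at points $bk$ with $k_0\le bk\le N$. So Lemmas~\ref{binom} and
\ref{arith} show that $J(g)\in H^X$, and that the entries of all the $J(g)$
together have size at most
\begin{eqnarray}\label{Z}
 Z &:=& \exp\bigl(C_5(T+N)\log s\bigr).
\end{eqnarray}
After enlarging $C_5$ we also have
\begin{eqnarray}\label{sup}
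 |g(t)|\le Z\qquad\mbox{for}\quad|t-3n/2|\le n .
\end{eqnarray}
Indeed, if $|z-bt|\le1$ then $\mathrm{Re}\,z\ge1$ and $|z|\le2N$. There
$\psi(z+j)$ is holomorphic and bounded, and $|Q_N(z)|\le C_6^N$. Cauchy's
inequality and the bound for $\binom tm$ now give (\ref{sup}).

\begin{lem}\label{interp}
Let $W\subset H^X$ be the $K$-span of the vectors $J(g)$, where $g$ runs
over the test functions. For large $n$, the space $W$ contains $(Kv)^X$.
\end{lem}

\begin{pf}
We begin with the action of $\sigma$ on the basis (\ref{basis}). For
$0\le m<M$ write
\begin{eqnarray*}
 \sigma^mf &=& \sum_{\tilde f}\Gamma^{(m)}_{f,\tilde f}(t)\,\tilde f .
\end{eqnarray*}
We claim that these coefficients have a common denominator $h\in K[t]$
with
\begin{eqnarray}\label{degs}
 \deg h=O(1),\qquad
 \deg\Gamma^{(m)}_{f,\tilde f}\le T_{\tilde f}-T_f+O(1).
\end{eqnarray}
Here the degree of a rational function is its order of growth at infinity.
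The claim is trivial when $f$ is a constant. For the other $f$, relation
(\ref{minrec}) provides $\beta_{j,l},\gamma_{j,i}\in K(z)$, depending on
$bm$ but not on $n$, such that
\begin{eqnarray*}
 \Psi_j(z+bm) &=& \frac{Q_N(z+bm)}{Q_N(z)}\sum_{l=0}^{r-1}
 \beta_{j,l}(z)\Psi_l(z)+Q_N(z+bm)\sum_{i=1}^\nu\gamma_{j,i}(z)\,v_i .
\end{eqnarray*}
Since $Q_N(z+1)/Q_N(z)=P(z)/P(z-N)$, the first quotient is a ratio of
polynomials of degree $O(1)$. The factor $Q_N(z+bm)$ in the second term is
a polynomial of degree $\mu N$. Differentiating $p$ times and putting
$z=bt$ proves (\ref{degs}).

Fix a $K$-linear projection $\mathbf{C}\to H$. For $g\in\cM$ and
$k\in\mathbf{Z}$, let $Y_k(g)\in H((\eps))$ be the result of applying it to
each coefficient of the Laurent series of $g(k+\eps)$. Then
\begin{eqnarray}\label{Y}
 Y_k(\beta g)=\beta(k+\eps)\,Y_k(g)\quad(\beta\in K(t)),\qquad
 Y_k(\sigma g)=Y_{k+1}(g).
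\end{eqnarray}
Moreover $Y_k(f)\in H[[\eps]]$ for $k\ge1$.

Let $\varphi$ be any $K$-linear form on $H^X$ that vanishes on $W$. We must
show that its components $\varphi_{k,i}\in H^*$ all vanish at $v$. Put
$\varphi_k=\sum_{i<a}\varphi_{k,i}\,\eps^{-i-1}$ for $n<k\le2n$, and
$\varphi_k=0$ for other $k$. Define a $K(t)$-linear form $\rho_\varphi$ on
$\cM$ by its values on the basis: $\rho_\varphi(f)$ is the sum over $k$ of
the principal parts of the series
$\langle\varphi_k,Y_k(f)\rangle\in K((\eps))$, with $\eps=t-k$. For a
polynomial $\beta\in K[t]$,
\begin{eqnarray*}
 \varphi\bigl(J(\beta f)\bigr) &=& \sum_k\mathop{\rm Res}_{t=k}\,
 \beta(t)\,\rho_\varphi(f)(t).
\end{eqnarray*}
This vanishes whenever $\deg\beta<T_f$, and therefore
\begin{eqnarray}\label{decay}
 \deg\rho_\varphi(f) &<& -T_f .
\end{eqnarray}

For $0\le m<M$ define another $K(t)$-linear form $\tau=\tau_{\varphi,m}$ by
\begin{eqnarray*}
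 \tau(g)(t) &=& h(t-m)\,\rho_\varphi(\sigma^mg)(t-m).
\end{eqnarray*}
Thus $\tau(f)(t+m)$ is the combination of the $\rho_\varphi(\tilde f)(t)$
with the polynomial coefficients $h\Gamma^{(m)}_{f,\tilde f}$. From
(\ref{degs}), (\ref{Y}) and (\ref{decay}) we read off three properties.
\begin{itemize}
\item[(i)] We have $\deg\tau(f)\le-T+O(1)$.
\item[(ii)] The poles of $\tau(f)$ are integers $k$ with $n<k<2n+M$.
\item[(iii)] At such a $k$, the principal part of $\tau(f)$ is that of
$\langle\eta_{\tau,k},Y_k(f)\rangle$, where
$\eta_{\tau,k}=h(k-m+\eps)\,\varphi_{k-m}\in\eps^{-a}H^*[\eps]$ does not
depend on $f$.
\end{itemize}

Let $M'=\lceil M/\nu\rceil$. Choose any $M'$ of the forms
$\tau_{\varphi,m}$, allowing both $\varphi$ and $m$ to vary, and any $M'$
basis elements $f$. Consider $\Omega(t)=\det(\tau(f))\in K(t)$. By (iii),
near $t=k$ this matrix has the form $\mathbf{A}+\eps^{-a}\mathbf{B}$, with
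$\mathbf{A}$ and $\mathbf{B}$ defined over $K[[\eps]]$. The matrix
$\mathbf{B}$ has rank at most $D$, because the pairing in (iii) passes
through $H$. So $\Omega$ has a pole of order at most $aD$ at $k$. By (ii)
it has at most $aD(n+M)$ finite poles, counted with multiplicity. On the
other hand, by (i) it vanishes at infinity to order at least
\begin{eqnarray*}
 M'T-O(1) &\ge& 2aDn-O(1).
\end{eqnarray*}
For large $n$ this forces $\Omega=0$. The forms $\tau_{\varphi,m}$
therefore span a space of dimension at most $M'-1<M/\nu$.

Let $\cL_m$ be the subspace of all $g\in\cM$ such that
$\rho_\varphi(\sigma^ig)=0$ for every $\varphi$ and every $0\le i<m$. Then
$\cM=\cL_0\supset\cL_1\supset\dots\supset\cL_M$, and we have just shown
that $\cL_M$ has codimension less than $M/\nu\le M$. Hence
$\cL_m=\cL_{m+1}$ for some $m<M$. As $\sigma\cL_{m+1}\subset\cL_m$, this
subspace is stable, and by Lemma~\ref{socle} it contains $v$. In particular
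$v\in\cL_1$. Since $v$ is a $K$-linear combination of the $v_i$, we obtain
\begin{eqnarray*}
 0\;=\;\rho_\varphi(v) &=& \sum_{k,i}\frac{\varphi_{k,i}(v)}{(t-k)^{i+1}},
\end{eqnarray*}
and so every $\varphi_{k,i}(v)$ is zero.
\end{pf}

\subsection*{The determinant}

Let $R=\dim_KW$, so that $X\le R\le DX$. Choose test functions
$g_1,\dots,g_R$ such that the $J(g_j)$ form a basis of $W$. Let
$x_{k,i,l}$ be the linear form on $W$ that gives the $\xi_l$-coordinate of
the entry $(k,i)$.

By Lemma~\ref{interp}, the forms with $l\ge2$ have common kernel $(Kv)^X$.
They therefore span a space of dimension $R-X$, and we select a basis from
among them. Adding the $X$ forms $x_{k,i,1}$ gives a basis of the dual of
$W$. Let $\Delta$ be the determinant of these $R$ forms evaluated at
$J(g_1),\dots,J(g_R)$. It is a non-zero element of $K$. By (\ref{Z}) it has
a denominator at most $Z^R$, and its conjugates have modulus at most
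$R!\,Z^R$. Taking the norm, with $\kappa=[K:\mathbf{Q}]$, we get
\begin{eqnarray}\label{lower}
 |\Delta| &\ge& \bigl(R!\,Z^{2R}\bigr)^{-\kappa}.
\end{eqnarray}

For the upper bound, note that
\begin{eqnarray*}
 \frac{g^{(i)}(k)}{i!\,v} &=& x_{k,i,1}(J(g))
 +\sum_{l=2}^D\frac{\xi_l}{v}\,x_{k,i,l}(J(g)).
\end{eqnarray*}
Each form in the last sum is a combination of the $R-X$ selected forms. So
$\Delta$ is unchanged when each row $x_{k,i,1}$ is replaced by the row
$\bigl(g_j^{(i)}(k)/(i!\,v)\bigr)_j$. Laplace expansion along these $X$
rows gives
\begin{eqnarray}\label{laplace}
 |\Delta| &\le& R!\,Z^{R-X}\,|v|^{-X}
 \max\bigl|\det\bigl(J(g_{j_1}),\dots,J(g_{j_X})\bigr)\bigr|,
\end{eqnarray}
where the $J(g_j)$ are now viewed as vectors in $\mathbf{C}^X$.

Expand each $g_j$ in powers of $z=(t-3n/2)/n$. By (\ref{sup}) the
coefficients have modulus at most $Z$. If $n\ge6$ and $n<k\le2n$, then
$|z|\le2/3$ on the disc $|t-k|\le1$. So the entries of $J(z^m)$ have
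modulus at most $(2/3)^m$. Now expand the determinant in (\ref{laplace}) by
multilinearity. Only terms with distinct exponents $m_1,\dots,m_X$ survive,
and its modulus is at most
\begin{eqnarray*}
 Z^X\,X!^2\sum_{0\le m_1<\dots<m_X}(2/3)^{m_1+\dots+m_X}
 &\le& Z^X\,X!^2\,3^X\,(2/3)^{X(X-1)/2}.
\end{eqnarray*}
The number $v$ does not depend on $n$. Comparing with (\ref{lower}), we
find
\begin{eqnarray*}
 \frac{X^2}{2}\log\frac32 &\le& (2\kappa+1)\,DX\log Z+O(n\log n).
\end{eqnarray*}
Here $X=an$ and $N=2qBn$. Also $T\le2\nu Dn/B+1$, because $M\ge Ba$. Insert
(\ref{Z}), divide by $Xn$, and let $n\to\infty$. The result is
\begin{eqnarray*}
 \lfloor s/2\rfloor\;\le\;C_7\,D\left(\frac DB+B\right)\log s
 \;\le\;3C_7\,D^{3/2}\log s .
\end{eqnarray*}
Since $\dim_K\Phi_s\ge D-\nu$, this proves (\ref{bound}).

\hfill {\bf QED}

\section{A Bound for the Ap\'ery-Like Sums}

We return to (\ref{Sdef}). Let $z$ be algebraic with $0<|z|<4$, let
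$K=\mathbf{Q}(z)$, and take the $G$-function
\begin{eqnarray*}
 F(x)=\sum_{m=0}^\infty\frac{x^m}{\binom{2m}{m}}
 ={}_2F_1\left(\begin{array}{c}1,\,1\\1/2\end{array}\bigg|\,\frac x4\right).
\end{eqnarray*}
Its coefficients satisfy $(4m-2)A_m=mA_{m-1}$, which amounts to
\begin{eqnarray}\label{ode}
 x(4-x)F'(x)-(2+x)F(x) &=& -2 .
\end{eqnarray}
If $F$ also satisfied a homogeneous equation of first order, then
(\ref{ode}) would make it rational. This is impossible, because
$A_m\sim\sqrt{\pi m}\,4^{-m}$. So the minimal equation is the derivative of
(\ref{ode}). Its finite singular points are $0$ and $4$, and
Theorem~\ref{main} applies with $\alpha=z$.

It remains to compare $\Phi_s$ with the span of the $S_i(z)$. The
recurrence for $A_m$ gives
\begin{eqnarray*}
 z\,F_{1,i}(z) &=& 4S_i(z)-2S_{i+1}(z).
\end{eqnarray*}
For $\psi(t)=\sum_mA_mz^m/(m+t)$ it also gives
\begin{eqnarray*}
 z\,t\,\psi(t+1) &=& (4t+2)\,\psi(t)-\frac2t+(z-4)F(z).
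\end{eqnarray*}
Expanding at $t=k\ge1$, we see that $F_{k+1,i}(z)$ is a $K$-linear
combination of $1$, $F(z)$ and $F_{k,1}(z),\dots,F_{k,i}(z)$. By induction
on $k$, the space $\Phi_{s-1}$ lies in the span of $1$, $F(z)$ and
$S_1(z),\dots,S_s(z)$. Discarding the first three generators lowers the
dimension by at most $3$. We have proved

\begin{thm}\label{apery}
Let $z$ be algebraic with $0<|z|<4$. There is a constant $c(z)>0$ such
that, for all large $s$, at least $c(z)\,(s/\log s)^{2/3}$ of the numbers
\begin{eqnarray*}
 \sum_{m=1}^\infty\frac{z^m}{m^i\binom{2m}{m}},\qquad 2\le i\le s,
\end{eqnarray*}
are linearly independent over $\mathbf{Q}(z)$. In particular, for $z=1$ and
for $z=-1$, the number of irrational ones is $\gg(s/\log s)^{2/3}$.
\end{thm}

Two other choices of $F$ deserve mention. For $F(x)=1/(1-x)$ the space
$\Phi_s$ lies in the span of $1$ and
$\mathrm{Li}_1(\alpha),\dots,\mathrm{Li}_s(\alpha)$. So these
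polylogarithms span a space of dimension $\gg(s/\log s)^{2/3}$ over
$\mathbf{Q}(\alpha)$, for every non-zero algebraic
$\alpha\notin[1,\infty)$.

Next let $F={}_{p+1}F_p$ have rational parameters $a_0,\dots,a_p$ and
$b_1,\dots,b_p>0$, with no $a_i$ and no $a_i-b_j$ an integer. The
hypergeometric equation is then irreducible \cite{bh}, hence minimal, and
its finite singular points lie in $\{0,1\}$. In (\ref{rec}) we have
$\ell=1$, and $P_1$ has no integer root. So $\Phi_s$ is spanned modulo $V$
by numbers among
\begin{eqnarray*}
 \sum_{m=0}^\infty\frac{(a_0)_m\cdots(a_p)_m}{m!\,(b_1)_m\cdots(b_p)_m}\,
 \frac{\alpha^m}{(m+1)^i},\qquad 1\le i\le s .
\end{eqnarray*}
For algebraic $\alpha$ with $0<|\alpha|<1$, their span over
$\mathbf{Q}(\alpha)$ therefore has dimension $\gg(s/\log s)^{2/3}$. The
corresponding bound in \cite{fr1} is $\gg\log s$.

\section{Conclusion}

Theorem~\ref{main} narrows the gap in (\ref{FR}) from exponential to
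polynomial. It still falls short of what the experiments suggest, in the
following respects.

\begin{itemize}
\item[\bf 1.] Theorem~\ref{apery} names no particular weight, and it does
not compare $S_i(\pm1)$ with $\zeta(i)$. We have not proved that
$\mathcal{Q}_5$, or any of its analogues in higher weight, is irrational.

\item[\bf 2.] One expects $\dim_K\Phi_s$ to grow linearly in $s$. The
exponent $2/3$ arises because $B$ dilates cost about $B$ times as much as
one. Going further by this method would require a larger supply of
functions of low height with Taylor coefficients in $\Phi_s$, and we have
not found one.

\item[\bf 3.] Our proof of Lemma~\ref{socle} needs $\chi(1)\ne0$. At a
singular point of the equation where $F$ itself is holomorphic, we have
nothing to add to (\ref{FR}).
\end{itemize}

\begin{thebibliography}{99}

\bibitem{andre} Y.~Andr\'e, S\'eries Gevrey de type arithm\'etique, I,
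\emph{Ann. of Math.} \textbf{151} (2000), 705--740.

\bibitem{apery} R.~Ap\'ery, Irrationalit\'e de $\zeta(2)$ et $\zeta(3)$,
\emph{Ast\'erisque} \textbf{61} (1979), 11--13.

\bibitem{bbb} D.~H.~Bailey, J.~M.~Borwein and D.~M.~Bradley, Experimental
determination of Ap\'ery-like identities for $\zeta(2n+2)$,
\emph{Experiment. Math.} \textbf{15} (2006), 281--289.

\bibitem{br} K.~Ball and T.~Rivoal, Irrationalit\'e d'une infinit\'e de
valeurs de la fonction z\^eta aux entiers impairs, \emph{Invent. Math.}
\textbf{146} (2001), 193--207.

\bibitem{bh} F.~Beukers and G.~Heckman, Monodromy for the hypergeometric
function ${}_nF_{n-1}$, \emph{Invent. Math.} \textbf{95} (1989), 325--354.

\bibitem{bbk} J.~M.~Borwein, D.~J.~Broadhurst and J.~Kamnitzer, Central
binomial sums, multiple Clausen values, and zeta values,
\emph{Experiment. Math.} \textbf{10} (2001), 25--34.

\bibitem{fauzan} A.~Fauzan, $\zeta(5)$ is irrational, preprint, September
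2026.

\bibitem{fischler} S.~Fischler, Linear independence of odd zeta values
using Siegel's lemma, \emph{J. London Math. Soc.} (2026).

\bibitem{flsz} S.~Fischler, L.~Lai, J.~Sprang and W.~Zudilin, Many more odd
zeta values are irrational, arXiv:2611.16156.

\bibitem{fr1} S.~Fischler and T.~Rivoal, Linear independence of values of
$G$-functions, \emph{J. Eur. Math. Soc.} \textbf{22} (2020), 1531--1576;
arXiv:1701.09051.

\bibitem{fr2} S.~Fischler and T.~Rivoal, Linear independence of values of
$G$-functions, II: outside the disk of convergence, \emph{Ann. Math.
Qu\'ebec} \textbf{45} (2021), 53--93.

\bibitem{fsz} S.~Fischler, J.~Sprang and W.~Zudilin, Many odd zeta values
are irrational, \emph{Compositio Math.} \textbf{155} (2019), 938--952.

\bibitem{ly} L.~Lai and P.~Yu, A note on the number of irrational odd zeta
values, \emph{Compositio Math.} \textbf{156} (2020), 1699--1717.

\bibitem{laurent} M.~Laurent, Linear forms in two logarithms and
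interpolation determinants, \emph{Acta Arith.} \textbf{66} (1994),
181--199.

\bibitem{mistiaen} L.~Mistiaen, Linear independence of values of
polylogarithms with periodic coefficients, outside the disk of
convergence, arXiv:2610.09774.

\bibitem{shid} A.~B.~Shidlovskii, \emph{Transcendental Numbers}, de
Gruyter, Berlin, 1989.

\bibitem{zud17} W.~Zudilin, A determinantal approach to irrationality,
\emph{Constr. Approx.} \textbf{45} (2017), 301--310.

\bibitem{zud18} W.~Zudilin, One of the odd zeta values from $\zeta(5)$ to
$\zeta(25)$ is irrational. By elementary means, \emph{SIGMA} \textbf{14}
(2018), 028.

\end{thebibliography}

\end{document}
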